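# Planar posets have unbounded page number

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1989 Nowakowski and Parker asked whether posets with a planar diagram have bounded page number. The question has remained open even for the larger class of upward planar graphs, where the best known lower bound is 5. We answer it in the negative: there are $n$-element planar posets, with diagrams of bounded degree and bounded treewidth, whose page number is $\Omega(\log n/\log\log n)$.

We also determine how many crossings upwardness can force in a drawing of a planar DAG of bounded degree. The worst case is $\Theta(n/\log n)$ crossings on a single edge and $\Theta(n^{3/2})$ crossings in total. This answers two questions of Angelini et al.

## 1. Introduction

A drawing of a directed acyclic graph (DAG) is *upward* if every edge is a curve that rises strictly from its tail to its head. A DAG is *upward planar* if it has an upward drawing without crossings. A poset is *planar* if its diagram, the DAG of its cover relations, is upward planar.

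Let $\prec$ be a topological order of a DAG. Two edges *cross in* $\prec$ if their four ends are distinct and alternate. A *$k$-twist* is a set of $k$ pairwise crossing edges. The *page number*, or *stack number*, of the DAG is the least number of colours with which, for some topological order, the edges can be coloured so that crossing edges get different colours. The page number of a poset is that of its diagram. A $k$-twist requires $k$ colours.

### Previous results

Undirected planar graphs, for which any vertex order is allowed, need at most four pages [14]. Planar DAGs can need linearly many pages, but the standard examples are not upward planar [6, 9].

Nowakowski and Parker [13] asked whether planar posets have bounded page number. The same question for upward planar graphs is regarded as one of the main open problems on linear layouts [5, 8, 9, 12]. The known results are as follows.

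- **Lower bounds.** Nowakowski and Parker found a planar poset that needs 3 pages, and Hung [7] found one that needs 4. The best bound was 5, due to Merker [11] and to Jungeblut, Merker and Ueckerdt [8].
- **Upper bound.** Every $n$-vertex upward planar graph has page number $O((n\log n)^{2/3})$ [8].
- **Special classes.** The page number is bounded for series-parallel planar posets [1], upward planar 3-trees [5] and outerplanar DAGs [9].

### New results

**Theorem 1.** *For every $k\ge2$ there is a planar poset with $2^{O(k\log k)}$ elements such that every linear extension contains a $(k+1)$-twist of cover edges. Its diagram has maximum degree at most $6$ and treewidth at most $5$.*

*Consequently, planar posets, and hence upward planar graphs, have unbounded page number. The largest page number of an $n$-element planar poset is $\Omega(\log n/\log\log n)$.*

Angelini et al. [2] measure the price of upwardness by crossings rather than pages. The *upward local crossing number* of a DAG is the least $\kappa$ such that some upward drawing has at most $\kappa$ crossings on each edge. They prove that it is $O(n/\log n)$ for planar DAGs of bounded degree. Their unbounded lower bounds require either unbounded degree or nonplanar graphs.

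Their Problem 3 asks whether this number is bounded in terms of maximum degree and treewidth. Their Problem 4 asks whether it is $O(n^{1-\varepsilon})$ for planar DAGs of bounded degree. Both answers are negative.

**Theorem 2.** *There is a constant $c>0$ such that the following hold for all sufficiently large $n$.*

*(a) Some $n$-vertex planar DAG of maximum degree $3$ and treewidth at most $11$ has upward local crossing number at least $cn/\log n$.*

*(b) Some $n$-vertex planar DAG of maximum degree $4$ has at least $cn^{3/2}$ crossings in every upward drawing.*

*Both bounds are optimal, up to a constant factor, for planar DAGs of bounded degree.*

Upward drawings with few crossings per edge are also the subject of the thesis [4], which we have not been able to compare with Theorem 2.

### Method

We prove Theorem 1 by building a twist one edge at a time. At each stage, one end of every edge found so far lies in an interval $J$ of the order. A two-page gadget, the *frame*, supplies many nested edges that span $J$, together with one further edge that spans $J$ and crosses them all. Between the nested edges lie further frames, and the argument continues inside one of them.

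A frame fails only if a certain part of it, its *core*, meets $J$. If too many frames fail, their cores produce a large twist directly.

Three ideas come from earlier work. Growing a twist next to a family of nested edges was used in [9] for directed 2-trees, without upward planarity. The three-order pigeonhole argument in Lemma 4 adapts the lemma of Eppstein et al. [3] on pairwise intersecting triangles. The fences in Section 4 come from [8].

## 2. The construction

Fix $k\ge2$ and put $N=3k^3+2$.

### The frame

The frame consists of a directed path $v_0v_1\cdots v_{6N}$, called the *spine*, and three families of nested edges, called *rainbows*:

$$
\begin{aligned}
R_1&=\{\,v_jv_{3N-j}:0\le j<N\,\},\\
R_2&=\{\,v_{N+j}v_{5N-j}:0\le j<N\,\},\\
R_3&=\{\,v_{3N+j}v_{6N-j}:0\le j<N\,\}.
\end{aligned}
$$

Every edge is directed towards the larger index. The edges of a rainbow are its *rungs*. The rung with $j=0$ is *outermost*, and the rung with $j=N-1$ is *innermost*. Put

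$$s=v_0,\qquad p=v_N,\qquad z=v_{3N},\qquad q=v_{5N},\qquad t=v_{6N}.$$

The outermost rungs of $R_1,R_2,R_3$ are $sz,pq,zt$, respectively. The ends of the rungs lie along the spine as follows.

| $s$ to $p$ | $p$ to $v_{2N}$ | $v_{2N}$ to $z$ | $z$ to $v_{4N}$ | $v_{4N}$ to $q$ | $q$ to $t$ |
|---|---|---|---|---|---|
| tails of $R_1$ | tails of $R_2$ | heads of $R_1$ | tails of $R_3$ | heads of $R_2$ | heads of $R_3$ |

The *core* is the subpath $v_{2N+1}\cdots v_{4N-1}$. Its vertices are exactly the heads of $R_1$ and the tails of $R_3$.

We *mark* the edges of the core, all rungs of $R_1$ and $R_3$, and the edge $pq$. The marked edges form a forest, consisting of the core with pendant leaves and the separate edge $pq$. The twist we find will use only marked edges. The other edges serve only to constrain the order.

Let $s^\circ t^\circ$ and $p^\circ q^\circ$ be consecutive rungs of one rainbow, with $s^\circ t^\circ$ the outer one. Together with the spine edges $s^\circ p^\circ$ and $q^\circ t^\circ$ they form a quadrilateral, called a *cell*. Each rainbow has $N-1$ cells.

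### The recursion

Let $H_1$ be a frame. To obtain $H_{d+1}$, take a frame and add a new copy of $H_d$ for each cell. Join the copy to its cell by the four unmarked edges

$$s^\circ\to s,\qquad p\to p^\circ,\qquad q^\circ\to q,\qquad t\to t^\circ. \tag{1}$$

Here $s,p,q,t$ belong to the copy. The named vertices, core and rainbows of a copy of $H_d$ always mean those of its top-level frame.

All frames are vertex-disjoint, so the marked edges of $H_d$ form a forest. By induction, every vertex of $H_d$ lies on a directed path from $s$ to $t$.

**Lemma 3.** *$H_d$ has an upward planar drawing whose left boundary is the path $v_0\cdots v_Nv_{5N}\cdots v_{6N}$.*

*Proof.* Draw the spine vertically, with $R_2$ on its left and $R_1,R_3$ on its right. This proves the case $d=1$, and every cell bounds an inner face.

Given the drawing of $H_d$, put a new vertex $s^\circ$ below it and a new vertex $t^\circ$ above it. Put $p^\circ$ and $q^\circ$ to its left, so that $p,p^\circ,q^\circ,q$ have increasing heights. The edges (1), the path $s^\circ p^\circ q^\circ t^\circ$ on the left, and the edge $s^\circ t^\circ$ on the right can all be added upward and without crossings.

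The result is a drawing of one cell with a copy of $H_d$ inside it. Reflect it if necessary. By an increasing change of heights and a rescaling of each horizontal cross-section, it can be mapped onto any cell of a frame, with corresponding corners matched. These operations preserve upwardness and planarity. Doing this for every cell gives the required drawing of $H_{d+1}$. ∎

## 3. Forcing a twist

Let $G=H_{k+1}$. **Throughout this section, suppose that $\prec$ is a topological order of $G$ with no $(k+1)$-twist of marked edges.** We derive a contradiction.

An *interval* is a nonempty set of vertices that are consecutive in $\prec$. For sets $A$ and $B$, we write $A\prec B$ if every vertex of $A$ precedes every vertex of $B$. An edge $uv$ *spans* an interval $J$ if $u\prec J\prec v$. All copies of $H_d$ below are copies created by the recursive construction of $G$.

**Lemma 4.** *Let $R$ be a rainbow of a copy of $H_d$, where $d\ge2$. Let $uw$ be its innermost rung, and let $I=\{v:u\preceq v\preceq w\}$. Then some copy of $H_{d-1}$ in a cell of $R$ has its core disjoint from $I$ and satisfies $p\prec I\prec q$.*

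*Proof.* Number the copies in the cells of $R$ as $1,\dots,N-1$, from the inside out. In the frame of copy $i$, let $L_i$ be the set of spine vertices from $s$ to $p$, and let $U_i$ be the set of spine vertices from $q$ to $t$. The edges (1) give

$$L_{N-1}\prec\cdots\prec L_1\prec I\prec U_1\prec\cdots\prec U_{N-1}. \tag{2}$$

In particular, every copy satisfies $p\prec I\prec q$.

Call a copy *bad* if its core meets $I$. Write $s_i,z_i,t_i$ for the vertices $s,z,t$ of copy $i$. We count the bad copies according to the position of $z_i$.

**Case 1: $z_i\in I$.** Suppose there are more than $k^2$ such copies. By the Erdős–Szekeres theorem, for some $k+1$ of them the position of $z_i$ is monotone in $i$. If it is increasing, then by (2) the marked edges $z_it_i$ form a twist. If it is decreasing, then the marked edges $s_iz_i$ form a twist. So there are at most $k^2$ such copies.

**Case 2: $I\prec z_i$.** Let $x_i$ be the last core vertex of copy $i$ that lies in $I$, and let $y_i$ be its successor on the spine. Then $I\prec y_i\preceq z_i$. Hence both $x_i$ and $y_i$ are heads of rungs of the rainbow $R_1$ of copy $i$. We therefore have three marked edges

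$$a_ix_i,\qquad b_iy_i,\qquad x_iy_i,\qquad\text{with }a_i,b_i\in L_i.$$

On the bad copies in this case, define three partial orders:

$$
\begin{aligned}
i<_1j&\iff L_i\prec L_j\ \text{ and }\ x_i\prec x_j,\\
i<_2j&\iff L_i\prec L_j\ \text{ and }\ y_i\prec y_j,\\
i<_3j&\iff x_i\prec x_j\ \text{ and }\ y_i\prec y_j.
\end{aligned}
$$

All the sets $L_i$ precede $I$, all the vertices $x_i$ lie in $I$, and all the vertices $y_i$ follow $I$. Thus a chain in $<_1$, $<_2$ or $<_3$ gives a twist of the edges $a_ix_i$, $b_iy_i$ or $x_iy_i$, respectively. Every chain therefore has at most $k$ elements.

Any two of these copies are comparable in one of the three orders. Indeed, of the comparisons of $L_i$ with $L_j$, of $x_i$ with $x_j$, and of $y_i$ with $y_j$, two must have the same direction.

Label copy $i$ by $(h_1,h_2,h_3)\in\{1,\dots,k\}^3$, where $h_r$ is the size of a longest $<_r$-chain ending at $i$. Comparable copies have different labels, so there are at most $k^3$ copies in this case.

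**Case 3: $z_i\prec I$.** Take the first core vertex in $I$ and its predecessor on the spine. The predecessor lies before $I$, and both vertices are joined to $U_i$ by marked rungs of $R_3$. The argument of Case 2, with the order reversed, bounds the number of these copies by $k^3$.

Altogether there are at most $2k^3+k^2<N-1$ bad copies. ∎

**Lemma 5.** *Let $H$ be a copy of $H_d$, where $1\le d\le k+1$. Let $J$ be an interval that is disjoint from the core of $H$ and satisfies $p\prec J\prec q$. Then $H$ contains a $d$-twist of marked edges, each of which spans $J$.*

*Proof.* We use induction on $d$. For $d=1$, take the edge $pq$.

Let $d\ge2$. Every core vertex lies either before or after $J$. Choose a rainbow $R$ and a marked edge $g$ of the frame of $H$ as follows.

| Position of $J$ | $R$ | $g$ | inner end of $g$ | outer end of $g$ |
|---|---|---|---|---|
| before the whole core | $R_1$ | $pq$ | $p$ | $q$ |
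| between two core vertices, before $z$ | $R_2$ | $sz$ | $z$ | $s$ |
| between two core vertices, after $z$ | $R_2$ | $zt$ | $z$ | $t$ |
| after the whole core | $R_3$ | $pq$ | $q$ | $p$ |

The innermost rungs of $R_1,R_2,R_3$ are

$$v_{N-1}v_{2N+1},\qquad v_{2N-1}v_{4N+1},\qquad v_{4N-1}v_{5N+1}.$$

Let $I$ be the interval determined by the innermost rung of $R$, as in Lemma 4. In each row of the table:

1. $g$ spans $J$, and $J\subseteq I$;
2. the inner end of $g$ lies in $I$;
3. the outer end of $g$ lies before the tail, or after the head, of the outermost rung of $R$.

Let $H'$ be a copy of $H_{d-1}$ given by Lemma 4. Apply the induction hypothesis to $H'$ and the interval $I$. This gives a $(d-1)$-twist $T$ of marked edges of $H'$, each of which spans $I$ and hence $J$.

Let $e\in T$. By property 2, the inner end of $g$ lies strictly between the ends of $e$. By (1), all vertices of $H'$ lie strictly between the ends of the outermost rung of $R$. So, by property 3, the outer end of $g$ lies before both ends of $e$ or after both. Hence $g$ crosses $e$, and $T\cup\{g\}$ is the required twist. ∎

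Apply Lemma 5 to $G$ itself, with $J=\{v_{N+1}\}$. It gives a $(k+1)$-twist of marked edges, contrary to our assumption. We have proved the following.

**Proposition 6.** *Every topological order of $H_{k+1}$ contains a $(k+1)$-twist of marked edges.*

With Lemma 3, this shows that upward planar graphs have unbounded page number, even when they have a single source and a single sink.

## 4. From graphs to posets

The graph $G$ is not a poset diagram, because it has transitive edges. We now enforce its unmarked edges by gadgets that create no directed path between their ends.

Replace each unmarked edge $uv$ by a *fence*. This consists of two new directed paths $\alpha_1\cdots\alpha_{k+1}$ and $\beta_1\cdots\beta_{k+1}$, together with the edges

$$u\to\beta_1,\qquad \alpha_{k+1}\to v,\qquad \alpha_i\to\beta_i\quad(1\le i\le k+1).$$

Call the resulting digraph $P$. We check that it has all the properties in Theorem 1.

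**Upward planarity.** The points

$$u=(0,0),\qquad \alpha_i=(-1,2i-1),\qquad \beta_i=(1,2i),\qquad v=(0,2k+3)$$

give an upward planar straight-line drawing of a fence, with $u$ lowest and $v$ highest. Squeeze this drawing into a thin neighbourhood of the edge $uv$ in the drawing from Lemma 3. Thus $P$ is upward planar, and in particular acyclic.

**$P$ is a diagram.** We must show that no edge has a longer directed path from its tail to its head.

A directed path can enter a fence only at $\beta_1$, and it then cannot leave. So a directed path between two vertices of $G$ uses only marked edges. Since these form a forest, no marked edge is transitive.

The edge $u\beta_1$ is not transitive, because the only other in-neighbour of $\beta_1$ is the source $\alpha_1$. Symmetrically, $\alpha_{k+1}v$ is not transitive.

Finally, a directed path between two new vertices of the same fence cannot leave the fence. Otherwise it would contain a marked path from $v$ to $u$, and $G$ would have a directed cycle. The new vertices induce the diagram of a product of two chains, which has no transitive edge.

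**The twist.** Suppose that a topological order $\prec$ of $P$ has no $(k+1)$-twist. In each fence we have $\beta_1\prec\alpha_{k+1}$, since otherwise the $k+1$ edges $\alpha_i\beta_i$ would cross pairwise. Hence

$$u\prec\beta_1\prec\alpha_{k+1}\prec v.$$

So $\prec$ restricts to a topological order of $G$. By Proposition 6, it contains a $(k+1)$-twist of marked edges. All these edges belong to $P$, a contradiction.

**Degree and size.** In each frame, $z$ is incident with two spine edges, two rungs and at most two edges of type (1). Every other vertex is incident with at most two spine edges, one rung and two edges of type (1). Fences preserve these degrees, and their new vertices have degree at most 3. So the maximum degree is at most 6.

By induction, $|V(H_d)|\le(7N)^d$. Since $G$ has at most $3|V(G)|$ edges,

$$|V(P)|\le(6k+7)(7N)^{k+1}=2^{O(k\log k)}.$$

Adding isolated elements gives the bound $\Omega(\log n/\log\log n)$ for every large $n$.

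**Treewidth.** We show by induction that $H_d$ has a tree decomposition with bags of size at most 6, one of which contains $s,p,q,t$.

Put $x=v_{2N}$ and $y=v_{4N}$, and extend the three rainbows by the rungs $px,xy,yq$. The frame becomes a union of three ladders that meet only at their corners. The corner sets are

$$\{s,z,p,x\},\qquad \{p,q,x,y\},\qquad \{z,t,y,q\}.$$

Start with the two adjacent bags $\{s,p,x,z,q,t\}$ and $\{p,x,z,y,q,t\}$. For each ladder take a path of bags, each consisting of one square of the ladder and the two ends of its added rung. Attach the outermost of these bags to a starting bag that contains the ladder's four corners.

Every cell now lies in a bag. Connect that bag to the decomposition of the corresponding copy through four bags of size 5, which exchange $s^\circ,p^\circ,q^\circ,t^\circ$ for the copy's $s,p,q,t$, one at a time. This completes the induction.

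For each fence, attach the path of bags $\{u,v,\alpha_i,\beta_i,\alpha_{i+1},\beta_{i+1}\}$, $1\le i\le k$, to a bag containing $u$ and $v$. Thus $P$ has treewidth at most 5, and Theorem 1 is proved. ∎

## 5. Crossings in upward drawings

We now prove Theorem 2. As usual, an edge in a drawing contains no vertex other than its ends. We again use three bundles of edges along a spine, but now every two bundles interleave.

Let $S$ be an upward planar graph with a directed Hamiltonian path, cut into six consecutive blocks $B_1,\dots,B_6$. Choose sets $W_i\subseteq B_i$, each of size $M$. Assume that, in some upward planar drawing, $W_1,W_4,W_5$ lie on the right boundary and $W_2,W_3,W_6$ lie on the left boundary.

The cyclic order of these sets around the outer face is $W_1,W_4,W_5,W_6,W_3,W_2$. We can therefore add, in the outer face and without crossings, a perfect matching $E_j$ directed from $W_j$ to $W_{j+3}$, for $j=1,2,3$. The result is a planar DAG $S^+$. Each matching either preserves or reverses the order along the Hamiltonian path.

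For $i=2,3,4$ and each pair $(u,v)\in W_i\times W_{i+1}$, fix a path $\pi(u,v)$ between $u$ and $v$ in $S[B_i\cup B_{i+1}]$. These paths need not be directed. Suppose that each has at most $\ell$ edges and that, for each $i$, every edge lies on at most $\gamma$ of them.

**Lemma 7.** *Every upward drawing of $S^+$ has an edge with at least $M/(3\ell+6)$ crossings. It also has at least $M^3/(2\max\{M,\gamma\})$ pairs of crossing edges.*

*Proof.* The Hamiltonian path forces the blocks to appear in order from bottom to top. Choose edges $e_j=a_jb_j\in E_j$ for $j=1,2,3$, and put

$$\pi_1=\pi(a_2,a_3),\qquad \pi_2=\pi(a_3,b_1),\qquad \pi_3=\pi(b_1,b_2).$$

Let $Z_j$ consist of $\pi_j$ and the two chosen edges other than $e_j$. It has at most $\ell+2$ edges and does not depend on the choice of $e_j$.

We claim that $e_j$ crosses an edge of $Z_j$ for some $j$. A horizontal line between $B_3$ and $B_4$ meets each of $e_1,e_2,e_3$ exactly once. If two of the three points coincide, we are done. Otherwise, let $e_j$ contain the middle point.

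The other two points are joined by a curve in $Z_j$ that passes along $\pi_j$. Since $\pi_j$ lies in $B_{j+1}\cup B_{j+2}$, this curve stays strictly between the heights of $a_j\in B_j$ and $b_j\in B_{j+3}$. It starts to the left of $e_j$ and ends to the right of $e_j$, so it crosses $e_j$. This proves the claim.

Suppose each edge has at most $\kappa$ crossings. Once $j$ and the other two edges are fixed, at most $\kappa(\ell+2)$ choices of $e_j$ cross $Z_j$. Hence $M^3\le3M^2\kappa(\ell+2)$, which gives the first bound.

Now fix an ordered pair $(e,f)$ of crossing edges with $e\in E_j$. The number of triples with $e_j=e$ and $f\in Z_j$ is at most $M$ if $f$ is a matching edge, and at most $\gamma$ otherwise. Summing over ordered pairs gives the second bound. ∎

In the next two constructions, we add isolated vertices to reach exactly $n$ vertices.

**Proof of Theorem 2(a).** Let $Q_0$ be a single vertex, called a *terminal*. Form $Q_{r+1}$ from two copies of $Q_r$, a new source $\sigma$ and a new sink $\tau$. Join them in series by three edges, as $\sigma\to Q_r\to Q_r\to\tau$, and add the *shortcut* $\sigma\tau$.

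The graph $Q_r$ has $3\cdot2^r-2$ vertices, $2^r$ terminals and a directed Hamiltonian path. All its shortcuts can be drawn on one side of that path without crossings. By induction, every terminal lies on a source-to-sink path with at most $4r$ edges.

Let $S$ consist of six copies of $Q_r$, joined in series by single edges. These copies are the blocks $B_i$, and $W_i$ is the set of terminals of $B_i$. Draw the shortcuts of $B_i$ on the side opposite to the one prescribed for $W_i$. Then $S^+$ has maximum degree 3 and $\Theta(2^r)$ vertices. Lemma 7, with $M=2^r$ and $\ell=8r+1$, gives an edge with $\Omega(n/\log n)$ crossings.

For the treewidth, note that whenever two copies of $Q_h$ with $h\ge1$ are matched to each other, their halves are matched in pairs. Give each such pair a bag containing the sources and sinks of the two copies and of their four halves. Arrange these bags according to the recursion, under a root bag containing the sources and sinks of the six blocks. This is a tree decomposition with bags of size at most 12.

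**Proof of Theorem 2(b).** Take a grid with rows $1,\dots,12m+1$ and columns $0,\dots,m+1$. Direct the columns upward, the odd rows to the right and the even rows to the left. There is a directed Hamiltonian path that snakes through the rows, and tilting the rows slightly gives an upward planar drawing.

Call the edge of this path that joins one row to the next a *turn*. Obtain $S$ by subdividing each turn with $m$ new vertices. Each block $B_i$ consists of $2m$ consecutive rows and the turns that follow them; the last row is added to $B_6$. Let $W_i$ consist of the subdivision vertices of the $m$ turns of $B_i$ on the prescribed side. Then $M=m^2$, and $S^+$ has maximum degree 4 and $\Theta(m^2)$ vertices.

Suppose $u$ is the $h$-th subdivision vertex of the turn after row $r$, and $v$ lies on the turn after row $r'$. Let $\pi(u,v)$ run back along the turn to row $r$, along that row to column $h$, up that column to row $r'$, and then along row $r'$ and its turn to $v$.

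Using a given edge of a row or a turn restricts one of $u,v$ to at most $m$ choices. Using a given column edge restricts $u$ to at most $m$ choices. So we may take $\gamma=m^3$, and Lemma 7 gives at least $m^3/2=\Omega(n^{3/2})$ crossings.

**Optimality.** The upper bound $O(n/\log n)$ that matches (a) is proved in [2, Section 4].

For (b), consider any planar DAG of bounded degree. Recursive use of the planar separator theorem [10] gives a numbering $x:V\to\{1,\dots,n\}$ such that at most $w=O(\sqrt n)$ edges join any initial segment to its complement. Let $y$ be a topological numbering, and place each vertex $v$ at $(x(v),y(v))$.

Draw each edge $e=uv$ with two segments and a bend at $(x(v)+\varepsilon_e,\ y(u)+\tfrac12)$, where the numbers $\varepsilon_e$ are small and generic. Two first segments either share their tail or occupy disjoint ranges of heights, so they do not cross. Two second segments either share their head or lie in disjoint thin vertical strips, so they do not cross either. Each second segment meets at most $2w$ first segments. The drawing is upward and has at most $2w|E|=O(n^{3/2})$ crossings. ∎

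## 6. Open problems

The largest page number of an $n$-vertex upward planar graph is now known to lie between $\Omega(\log n/\log\log n)$ and $O((n\log n)^{2/3})$. Is it polylogarithmic?

Our construction does not settle two special cases listed in [8]: upward planar 2-trees and diagrams of planar lattices. The graph $H_{k+1}$ has a single source and sink but contains transitive edges, while the diagram $P$ has many sources and sinks.
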